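\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cx}{\mathfrak c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Volume, eta invariants and cosmetic surgery}
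\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cosmetic surgery conjecture asserts that distinct Dehn fillings of a three-manifold with incompressible torus boundary are distinct as oriented manifolds. Recent work settles it for knot exteriors in the three-sphere. We prove it for every three-manifold whenever the two slopes are at distance at least $58$. In particular, $1/n$- and $-1/n$-surgery on a non-trivial null-homologous knot in any closed three-manifold differ for $n\ge 29$, and a cosmetic generalized crossing change has order at most $28$. For hyperbolic manifolds we show that a cosmetic slope has normalized length at most $7.5832$, and we prove the conjecture for all slopes when the cusp area exceeds a universal constant. The key step is an inequality for the eta invariants of two fillings of equal volume, which comes from the convexity of volume on hyperbolic Dehn surgery space.
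\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cosmetic surgeries}
Let $M$ be a compact, connected, oriented three-manifold whose boundary is a torus. Write $M(r)$ for its Dehn filling along a slope $r$, and $\Delta(r,r')$ for the geometric intersection number of two slopes. Two distinct slopes form a \emph{cosmetic pair} if their fillings are diffeomorphic as oriented manifolds. A solid torus has many cosmetic pairs. Gordon's \emph{cosmetic surgery conjecture} \cite[Conjecture 6.1]{Gor91} says that it is essentially the only source of them.

\begin{conjecture}\label{conj}
If $\partial M$ is incompressible, then $M$ has no cosmetic pair.
\end{conjecture}

The best understood case is that of a knot exterior in $S^3$. There, Ni--Wu \cite{NW} and Hanselman \cite{Han} reduced the problem to the pairs $\pm2$ and $\pm1/n$. Daemi, Lidman and Miller Eismeier then used instanton homology to eliminate the infinite family.

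\begin{theorem}[\cite{DLME}]\label{thm:DLME}
For a non-trivial knot in $S^3$ and an integer $n\geq1$, the slopes $1/n$ and $-1/n$ are not a cosmetic pair.
\end{theorem}

A recent preprint of OpenAI \cite{OAI} treats the last pair $\pm2$, which completes the case of $S^3$.

Much less is known for general $M$. The conjecture holds for Seifert fibered $M$ \cite{YRong,Mat}, and there are results under homological or Floer-theoretic hypotheses, such as \cite{BL,IJT,Lee}. For hyperbolic $M$, Bleiler--Hodgson--Weeks \cite{BHW} showed that two sufficiently long slopes are not a cosmetic pair. Futer--Purcell--Schleimer \cite{FPS1,FPS2} made this effective: it suffices that both have normalized length at least
\[
\max\Big\{9.97,\ \sqrt{2\pi/\operatorname{sys}(M)+56}\Big\}.
\]
This has led to a verification for $686{,}095$ census manifolds \cite{GHHT}. The bound comes from recognizing the core of the filling as the shortest geodesic, so it degenerates with the systole of $M$. To our knowledge, no bound independent of $M$ was known. We give one.

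\begin{theorem}\label{thm:distance}
If $\partial M$ is incompressible and $r,r'$ is a cosmetic pair, then $\Delta(r,r')\le57$.
\end{theorem}

This extends Theorem~\ref{thm:DLME}, for $n\ge 29$, from $S^3$ to every three-manifold.

\begin{corollary}\label{cor:knots}
Let $K$ be a null-homologous knot that bounds no embedded disk in a closed oriented three-manifold $Y$. If $p/q$ and $p/q'$ are a cosmetic pair for $K$, then $|p(q-q')|\le57$. In particular, as oriented manifolds, $Y_{1/n}(K)\not\cong Y_{-1/n}(K)$ for $|n|\ge29$, and $Y_{1/n}(K)\not\cong Y$ for $|n|\ge58$.
\end{corollary}

\begin{proof}
The exterior of $K$ has incompressible boundary, and $\Delta(p/q,p/q')=|p(q-q')|$.
\end{proof}

For hyperbolic manifolds we prove more. The \emph{normalized length} of a slope is its length on a cusp cross-section scaled to have area one. The \emph{cusp area} is the area of the boundary of the maximal embedded horoball neighborhood of the cusp.

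\begin{theorem}\label{thm:hyp}
Suppose that $M$ is hyperbolic.
\begin{enumerate}[label=(\alph*)]
\item Both slopes of any cosmetic pair have normalized length at most $7.5832$. At most $60$ slopes belong to cosmetic pairs.
\item There is a constant $A_0$, independent of $M$, such that Conjecture~\ref{conj} holds for $M$ if its cusp area is at least $A_0$.
\end{enumerate}
The same holds if $M$ is irreducible and the JSJ piece containing $\partial M$ is hyperbolic, with length and area measured in that piece.
\end{theorem}

In $S^3$, Theorem~\ref{thm:DLME} reduced the conjecture to a finite list of slopes that does not depend on the knot. For hyperbolic knots there is such a list in every manifold.

\begin{corollary}
Fix a closed oriented three-manifold $Y$. As $K$ ranges over all null-homologous hyperbolic knots in $Y$, only finitely many $p/q$ occur in cosmetic pairs.
\end{corollary}

\begin{proof}
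As the normalized length of the meridian $\mu$ tends to infinity, $K$ becomes a geodesic in a hyperbolic metric on $Y$ whose length tends uniformly to zero \cite[Theorem 5.12]{HK08}. So that normalized length is bounded in terms of $Y$. Theorem~\ref{thm:hyp}(a) then bounds $|q|=\Delta(\mu,p/q)$. Homology shows that the two slopes of a cosmetic pair have the same $|p|$, and Corollary~\ref{cor:knots} bounds it.
\end{proof}

Theorem~\ref{thm:distance} also says something new about knots in $S^3$. A \emph{crossing circle} for $K$ is the boundary of a disk that meets $K$ twice with opposite signs. It is \emph{nugatory} if it also bounds a disk disjoint from $K$. The generalized cosmetic crossing conjecture predicts that twisting along a non-nugatory crossing circle always changes the knot. This is known asymptotically for each fixed crossing circle \cite{KLMWZ}, and for knots whose branched double cover is an L-space \cite{Lee}.

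\begin{corollary}
Let $K_n$ be obtained from a knot $K\subset S^3$ by $n$ full twists along a non-nugatory crossing circle $C$. If $|n|\ge29$, then $K_n$ is not isotopic to $K$.
\end{corollary}

\begin{proof}
We pass to branched double covers, as in \cite{LM}. Remove a ball neighborhood of the crossing disk, and let $M$ be the double cover of the remaining ball branched over $K$. Let $f$ be the slope covering $C$. The branched double covers of $K$ and $K_n$ are $M(r)$ and $M(r+2nf)$, where $\Delta(r,f)=1$. Suppose that the knots are isotopic. By Theorem~\ref{thm:distance}, some slope $\lambda$ compresses in $M$.

The order of $H_1(M(x))$ is a fixed multiple of $|x\cdot\lambda|$, where zero means infinite. It is odd for $x=r$. It is even for $x=f$, since $M(f)$ is branched over a two-component link. So $r\cdot\lambda$ is odd and $f\cdot\lambda$ is even, and $|(r+2nf)\cdot\lambda|=|r\cdot\lambda|$ forces $f=\pm\lambda$. By the equivariant loop theorem, $C$ is nugatory.
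\end{proof}

\begin{remark}
We do not prove Conjecture~\ref{conj}. For hyperbolic $M$, what remains are the slopes of normalized length at most $7.5832$ on cusps of area less than $A_0$. We have not computed $A_0$. For knots in $S^3$ our results do not recover Theorem~\ref{thm:DLME} when $n\le28$, nor the statement about ribbon homology cobordisms in \cite{DLME}.
\end{remark}

\begin{remark}
The hypotheses of Theorem~\ref{thm:distance} are needed. There is no bound for the solid torus. There is none for orientation-reversing diffeomorphisms, as the figure-eight knot shows. There is also none if $M$ has further boundary tori that are left unfilled, by Ren's examples \cite{Ren}.
\end{remark}

\subsection{The strategy and the convexity of volume}
Two slopes at distance $\Delta$ determine an orbifold cobordism $W$ from $M(r)$ to $M(r')$ with a single cone point of order $\Delta$. For $\pm1$-surgery it is, up to orientation, the cobordism with an $\mathbb{RP}^3$ end in \cite{DLME}, with that end coned off. If the pair is cosmetic, then the two ends can be glued. This gives a closed orbifold $X$ with signature $\pm1$ and orbifold Euler characteristic $1/\Delta$. We estimate the number $k=\pm\Delta\,p_1(X)$ in two ways.

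The signature theorem expresses $k$ through a Dedekind sum, and elementary arithmetic gives $|k|\ge2$.

On the other hand, a path in hyperbolic Dehn surgery space from $r$ to $r'$ gives a family of flat connections, and so expresses $k$ through the complex lengths of peripheral curves. Formulas of this kind for the eta invariant go back to Yoshida \cite{Yos} and Meyerhoff--Neumann \cite{MN}. In the quadratic approximation of Neumann--Zagier \cite{NZ}, equal volumes mean equal normalized lengths, and then $k=-2\cos\theta$, where $\theta$ is the angle between the slopes. Our main observation is that the inequality $|k|<2$ holds exactly, with no error term. We take the path to be a level curve of the volume, and use the convexity of that curve. In other words, $X$ would have to satisfy the strict Hitchin--Thorpe inequality $|p_1|<2\chi$, and it cannot.

The work of Hodgson--Kerckhoff \cite{HK05,HK08} supplies a convex region of universal size, which gives Theorem~\ref{thm:hyp}(a). For part (b), we show that this region grows without bound with the cusp area.

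\section*{Organization}
Section 2 defines an eta invariant for aspherical three-manifolds and proves the estimate on Dedekind sums. Section 3 reviews hyperbolic Dehn surgery space, proves the convexity inequality, and states two further propositions. Section 4 deduces Theorems~\ref{thm:distance} and \ref{thm:hyp}. The two propositions are proved in Sections 5 and 6.

\section{Adapted connections and numerical invariants}

All connections are complex linear connections on the complexified tangent bundle. The Pontryagin form of $\nabla$ is $p_1(\nabla)=-\frac1{8\pi^2}\tr(F\wedge F)$. If a vector field $X$ preserves $\nabla$, then its \emph{moment map} is the endomorphism $\Phi_X=\nabla_X-\operatorname{Lie}_X$. It satisfies
\begin{equation}\label{eq:moment}
\nabla\Phi_X=-\iota_XF.
\end{equation}

\begin{lemma}\label{lem:torus}
Let $\nabla$ be a connection on a four-manifold.
\begin{enumerate}[label=(\alph*)]
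\item If a nowhere zero vector field $X$ preserves $\nabla$ and $\Phi_X=0$, then $p_1(\nabla)=0$.
\item Suppose that a free action of a two-torus preserves $\nabla$. Let $\Phi_1,\Phi_2$ be the moment maps of a basis of its Lie algebra, and let $\theta_1,\theta_2$ be the dual coordinates on the orbits. Then
\[
p_1(\nabla)=\frac1{4\pi^2}\,d\beta\wedge d\theta_1\wedge d\theta_2,\qquad \beta=\tr(\Phi_1\nabla\Phi_2).
\]
\item If moreover $\Phi_j=\phi_j\Psi$ for functions $\phi_j$, and $\tr\Psi^2$ is constant, then $\beta=\tr(\Psi^2)\,\phi_1\,d\phi_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:moment}. For (b), use an invariant frame to write the connection form as $B+\Phi_1d\theta_1+\Phi_2d\theta_2$, with $B$ pulled back from the orbit space. Then
\[
\tr(F\wedge F)=-2\big(\tr(d_B\Phi_1\wedge d_B\Phi_2)-\tr(F_B[\Phi_1,\Phi_2])\big)\wedge d\theta_1\wedge d\theta_2,
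\]
and the expression in parentheses is $d\beta$. Part (c) holds because $2\tr(\Psi\nabla\Psi)=d\tr\Psi^2=0$.
\end{proof}

The complexified tangent bundle of a hyperbolic three-manifold is the bundle of germs of Killing fields \cite[\S2]{HK08}. It therefore has a canonical flat connection, for which the moment map of a Killing field $X$ is $-\operatorname{ad}_X$. For the torus acting on a cusp, the moment maps are multiples of a single nilpotent endomorphism. For the torus acting on a tube, they are
\begin{equation}\label{eq:tube}
\Phi_X=\cL(X)\Psi,
\end{equation}
where $\cL$ is the complex length and $\Psi$ is parallel with eigenvalues $0,1,-1$.

For a connection $\nabla$ on a closed oriented three-manifold $Y$, put
\[
\eta(Y,\nabla)=\frac13\re\int_Zp_1(\widetilde\nabla)-\sign(Z).
\]
Here $\partial Z=Y$, and $\widetilde\nabla$ is the sum of $\nabla$ and the trivial connection on a collar of $Y$. By the signature theorem this does not depend on $Z$ or $\widetilde\nabla$. For two connections joined by a connection $\widetilde\nabla$ on the cylinder, we have
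\begin{equation}\label{eq:transgress}
\eta(Y,\nabla_1)-\eta(Y,\nabla_0)=\frac13\re\int_{[0,1]\times Y}p_1(\widetilde\nabla).
\end{equation}

\begin{definition}
Let $Y$ be closed, oriented and aspherical. A \emph{decomposition} of $Y$ is a family of disjoint incompressible tori, each an orbit of a free torus action on its neighborhood, together with one of the following structures on each complementary piece.
\begin{enumerate}[label=(\roman*)]
\item A complete hyperbolic metric of finite volume, truncated along horospherical tori, for which the torus actions are isometric.
\item A Seifert fibration, given by local circle actions that are well defined up to inversion and are subactions of the torus actions near the boundary.
\end{enumerate}
A connection is \emph{adapted} to the decomposition if the following hold. Near each torus, it is invariant and has vanishing moment maps. On each Seifert piece, it is invariant under the local circle actions and has vanishing moment map for them. On each hyperbolic piece, it is the flat connection outside the cusps, and in the cusps it is invariant, with moment maps equal to a cutoff function times those of the flat connection.
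\end{definition}

Decompositions exist by geometrization. Adapted connections exist by invariant partitions of unity, since the moment map of a nowhere zero field $X$ can be removed by subtracting $\vartheta\otimes\Phi_X$, for an invariant one-form $\vartheta$ with $\vartheta(X)=1$.

\begin{proposition}\label{prop:eta}
The number $\eta(Y)=\eta(Y,\nabla)$ is the same for all decompositions of $Y$ and all adapted connections $\nabla$. It is thus an invariant of the oriented manifold $Y$.
\end{proposition}

For hyperbolic $Y$ this is the usual eta invariant. For graph manifolds, compare the limiting eta invariants of \cite{CG,XRong}.

\begin{proof}
Suppose first that two connections are adapted to the same decomposition. The linear path between them has vanishing Pontryagin form. This is clear where both are the flat connection. It follows from Lemma~\ref{lem:torus}(a) on the Seifert pieces, and from Lemma~\ref{lem:torus}(b),(c) in the cusps. Now apply \eqref{eq:transgress}. In particular, the depth at which the cusps are truncated does not matter.

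Next, suppose that two decompositions have isotopic tori and isotopic fibrations. By Mostow--Prasad rigidity and the classification of Seifert fibrations, corresponding pieces are related by diffeomorphisms that preserve the metrics or the local circle actions, and that are affine near the boundary. On the two sides of a torus these maps have the same linear part. So they differ by a translation, and can be joined by an equivariant map. The resulting diffeomorphism of $Y$ carries an adapted connection to an adapted connection.

It remains to change the tori and the fibrations. Suppose that a piece is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle. It has local torus actions throughout, and we may take all their moment maps to vanish. Such a connection is adapted to each fibration of the piece. In the case of $T^2\times I$, it also remains adapted when the piece is absorbed into a neighbor. Similarly, a torus along which the two adjacent fibrations match can be deleted without changing $\eta$.

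If $Y$ is not Seifert fibered, these moves lead to the JSJ decomposition. This is unique up to isotopy, as are the fibrations of its Seifert pieces other than the two just discussed \cite[Chapter 1]{AFW}. If $Y$ is Seifert fibered, first pass to a finite cover that is a circle bundle over an orientable surface. This multiplies \eqref{eq:transgress} by the degree. In the cover, the moves delete all the tori, and any two Seifert fibrations are related by an orientation-preserving diffeomorphism.
\end{proof}

For coprime integers $u$ and $\Delta\ge1$, the Dedekind sum is
\[
s(u,\Delta)=\frac1{4\Delta}\sum_{j=1}^{\Delta-1}\cot\frac{\pi j}\Delta\cot\frac{\pi ju}\Delta .
\]
It is odd in $u$, and it is unchanged when $u$ is inverted modulo $\Delta$. By the reciprocity law, $12\Delta\,s(u,\Delta)$ is an integer congruent to $u+u^{-1}$ modulo $\Delta$ \cite{RG}.

\begin{lemma}\label{lem:dedekind}
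For any choice of the two signs, the integer $k=\pm3\Delta\pm12\Delta\,s(u,\Delta)$ satisfies $|k|\ge2$.
\end{lemma}

\begin{proof}
We have $k\equiv\pm(u+u^{-1})$ modulo $\Delta$. If $k=0$, then $u^{-1}\equiv-u$. Hence $s(u,\Delta)=0$ and $|k|=3\Delta$, a contradiction.

If $k=\pm1$, then after possibly negating $u$ we have $1+u+u^2\equiv0$. The angles $A=\pi j/\Delta$, $B=uA$ and $C=u^2A$ then sum to a multiple of $\pi$, so
\[
\cot A\cot B+\cot B\cot C+\cot C\cot A=1.
\]
Since $u^3\equiv1$, each of the three terms sums over $j$ to $4\Delta\,s(u,\Delta)$. We recover the known value $12\Delta\,s(u,\Delta)=\Delta-1$. So $|k|\ge2\Delta+1$, again a contradiction.
\end{proof}

We write $\|Z\|$ for the simplicial volume of a compact three-manifold with toral boundary, scaled to agree with hyperbolic volume. It vanishes on Seifert manifolds. It is additive under connected sums and under gluing along incompressible tori, and subadditive under gluing along any tori \cite[\S6.5]{Thu}, \cite{Som}.

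\section{Hyperbolic Dehn surgery space}

\subsection{Radial deformations}
Let $P$ be a compact oriented three-manifold whose interior is complete hyperbolic of finite volume, with one distinguished cusp. Let $H$ be the first real homology of the corresponding torus, let $\Lambda\subset H$ be the integral lattice, and put $T=H/\Lambda$. Write $|c|$ for the normalized length of $c\in H$. We represent slopes by primitive vectors in $\Lambda$. Note that $\Delta(r,r')\le|r||r'|$.

We consider hyperbolic structures in which any other cusps stay complete, and the distinguished end is a tube $(0,\hat R)\times T$ with metric
\[
d\rho^2+\cosh^2\!\rho\,(\re\cL)^2+\sinh^2\!\rho\,(\im\cL)^2.
\]
Here the \emph{complex length} $\cL\colon H\to\C$ is a real linear isomorphism, and the \emph{tube radius} $\hat R$ is the largest value for which the tube embeds. The \emph{Dehn surgery coefficient} is the vector $c$ with $\cL(c)=2\pi i$. The \emph{visual area} $\cA$ is the area of $\C/\cL(\Lambda)$, so the torus $T_R=\{\rho=R\}$ has area $\cA\sinh R\cosh R$. The \emph{deficit} $v$ is $\Vol(P)$ minus the volume of the structure. If $c=tr$ for a slope $r$, then the completion is a cone metric on $P(r)$ with cone angle $2\pi/t$.

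Thurston's theorem gives such a structure for all large $c$, and these converge to the complete structure as $c\to\infty$. Put $R_0=\operatorname{arctanh}(1/\sqrt3)$, so that $\sinh^2R_0=1/2$. Follow each ray of $H$ inward from infinity for as long as the structures can be continued with $\hat R>R_0$. Let $\cD\subset H$ be the set of coefficients reached. Along a ray we use the parameter $\tau=-\log|c|$. Since $\dot\cL(c)=2\pi i$, we can write
\begin{equation}\label{eq:zeta}
\dot\cL=\cL+\zeta\re\cL,\qquad \zeta\in\C .
\end{equation}

The following statement collects what we use from Hodgson--Kerckhoff.

\begin{theorem}[\cite{HK08}]\label{thm:HK}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The set $\cD$ is open, and the structures depend smoothly on $c\in\cD$. The derivative of $c\mapsto\cL$ has as its image a complex line in $\operatorname{Hom}_\R(H,\C)$. A ray can be followed past a finite time $\tau_1$ if $\hat R$ stays bounded away from $R_0$ as $\tau\to\tau_1$.
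\item The Schl\"afli formula $dv=\frac{\cA}{4\pi}\im\big((d\cL)(c)\big)$ holds on $\cD$.
\item Let $R_0\le R<\hat R$ and $w=\sinh^2R$. On the complement of the tube of radius $R$, the derivative along a ray is represented by a harmonic one-form $\omega$ with values in Killing fields. For a universal constant $C$,
\[
\|\omega\|_{L^2}^2\le\frac{C\cA}{w+1}\Big(\frac{2w+1}w+2\re\zeta-w(2w+3)|\zeta|^2\Big).
\]
\item We have $\cA\ge h(\hat R)$, where $h(R)=3.3957\tanh R/\cosh2R$ is decreasing for $R\ge R_0$.
\end{enumerate}
\end{theorem}

Part (a) is the local parametrization theorem \cite[Theorem 1.4]{HK08}, together with the holomorphicity of complex length and the limiting argument of \cite[\S5]{HK08}. The bounds on volume and on the boundary tori needed for that argument follow from (b) and (c). Part (b) is due to Hodgson \cite{Hod}; see also \cite{NZ}. Part (c) is the Weitzenb\"ock inequality of \cite[\S2]{HK08}, with the boundary term of the standard form evaluated as in \cite[\S2]{HK05}; it underlies \cite[Proposition 5.5]{HK08}. Part (d) is \cite[Theorem 5.6]{HK08}. A cusp that is kept complete is a boundary component of infinite tube radius and zero visual area, and adds nothing to these estimates. When $M$ itself is hyperbolic, we use only the one-cusped case.

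The right side in (c) is non-negative exactly when $\zeta$ lies in the closed disk whose diameter is the interval $[-\frac{2w+1}{w(2w+3)},\frac1w]$. We may choose $w>1/2$, and then the left endpoint exceeds $-1$. So, for every $R$ as in (c) and with a new constant $C$,
\begin{equation}\label{eq:bounds}
\re\zeta>-1,\qquad|\zeta|\le\frac1{\sinh^2R},\qquad\|\omega\|_{L^2}^2\le\frac{C\cA}{\sinh^2R}.
\end{equation}
From (b) and \eqref{eq:zeta} we get, along a ray,
\begin{equation}\label{eq:ode}
\dot v=\cA/2,\qquad\dot\cA=(2+\re\zeta)\cA,\qquad\text{and hence}\qquad\cA\le\dot\cA\le4\cA,\qquad\cA\le8v .
\end{equation}

\begin{definition}
Let $\delta(P)$ be the supremum of the numbers $v_0$ such that every ray contains a point of $\cD$ with deficit $v_0$.
\end{definition}

For $0<v_0<\delta(P)$, the level set $\{v=v_0\}$ meets each ray once and transversely. It is therefore a smooth closed curve, symmetric under $c\mapsto-c$.

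\begin{lemma}\label{lem:delta}
If $|c|>7.5832$, then $c\in\cD$ and $v(c)<\min\{\delta(P),0.2\}$.
\end{lemma}

\begin{proof}
For $0<x<h(R_0)$, put $\phi(x)=2+1/\sinh^2(h^{-1}(x))$, and let
\[
\delta_0=\int_0^{h(R_0)}\frac{dx}{2\phi(x)}=0.1978\ldots
\]
While $\cA<h(R_0)$, Theorem~\ref{thm:HK}(d) gives $\hat R\ge h^{-1}(\cA)>R_0$. So the ray can be continued, and $\dot\cA\le\phi(\cA)\cA$. It follows that $dv\ge d\cA/2\phi(\cA)$. Thus $\cA$ cannot reach $h(R_0)$ before $v$ reaches $\delta_0$, and so $\delta(P)\ge\delta_0$.

The rest is the comparison made in \cite[Theorem 5.12]{HK08}. We have $\cA\le\cA_*$, where $\cA_*$ solves $\dot\cA_*=\phi(\cA_*)\cA_*$ and is asymptotic to $4\pi^2/|c|^2$ at infinity. This solution reaches $h(R_0)$ when $|c|^2=12\pi^2\sqrt e/3.3957$, which is less than $7.5832^2$. Before that time, $v\le\frac12\int\cA_*\,d\tau=\int d\cA_*/2\phi(\cA_*)<\delta_0$.
\end{proof}

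On large cusps the deformation goes much further. We prove the following in Section~\ref{sec:area}.

\begin{proposition}\label{prop:area}
For every $v_0>0$ there is a constant $A$ with the following property. If the distinguished cusp has area at least $A$, and every slope on it has normalized length at least $1/8$, then $\delta(P)\ge v_0$.
\end{proposition}

The next lemma controls the slopes that lie outside $\cD$. For hyperbolic fillings, compare \cite{Sto}.

\begin{lemma}\label{lem:cone}
If $r$ is a slope and $tr\in\cD$ for some $t\ge1$, then $\|P(r)\|\le\Vol(P)-v(tr)$. In particular, $\|P(r)\|<\Vol(P)$ for every slope $r$.
\end{lemma}

\begin{proof}
By Perelman's work, a closed oriented Riemannian three-manifold $Z$ with scalar curvature at least $-6$ has volume at least $\|Z\|$; see \cite{AST} and \cite[\S93]{KL}. By scaling, it suffices to approximate the volume of the cone metric by smooth metrics with scalar curvature at least $-6-o(1)$.

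Near the core, the cone metric is $d\rho^2+f^2d\theta^2+\cosh^2\!\rho\,dz^2$ with $f=t^{-1}\sinh\rho$. For any function $f(\rho)$, the scalar curvature of this metric is $-2(1+f''/f+\tanh\rho\cdot f'/f)$. Replace $f$ by the solution of $f''=(1-\varphi)f$ with $f(0)=0$ and $f'(0)=1$. Here $\varphi\ge0$ is supported in $[\epsilon,2\epsilon]$, and is chosen so that $f$ stays positive and $f'(2\epsilon)=1/t$. Sturm comparison gives $f'/f\le\coth\rho$. So the new metric is smooth and has scalar curvature at least $-6$. As $\epsilon\to0$, the new $f$ converges smoothly to the old one on a fixed interval of positive $\rho$, where we patch the two together.

If other cusps remain, then each has a metric $dx^2+e^{2g(x)}g_{\rm flat}$ with $g'=-1$. For any $g$ the scalar curvature is $-4g''-6(g')^2$. Far out in the cusp, let $g'$ increase to $0$ with $g''\le\epsilon$, and then take the double. Its simplicial volume is $2\|P(r)\|$, and its volume is arbitrarily close to twice that of the cone metric.
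\end{proof}

\subsection{Comparing two fillings}
Let $r,r'\in\Lambda$ be distinct slopes. For a path $c_t$ in $\cD$, $0\le t\le1$, with complex lengths $\cL_t$, put
\[
J(r,r';c_t)=\cL_0(r)\cL_0(r')+\int_0^1\cL_t(r)\,d\cL_t(r').
\]
The inequality at the heart of the paper is the following.

\begin{proposition}\label{prop:convex}
Suppose that $r,r'\in\cD$ have the same deficit, and that it is less than $\delta(P)$. Let $c_t$ be the arc of the level curve of $v$ that runs from $r$ to $r'$ in the positive cone that they span. Then $\re J(r,r';c_t)>-4\pi^2$.
\end{proposition}

\begin{proof}
Take determinants of real linear maps $H\to\C$ with respect to the basis $r,r'$. By \eqref{eq:zeta} and \eqref{eq:bounds}, the derivative along a ray satisfies $\det\dot\cL/\det\cL=1+\re\zeta>0$. By Theorem~\ref{thm:HK}(a), the derivative in any other direction is a complex multiple of this one. So $\det\dot\cL/\det\cL\ge0$ along every path in $\cD$.

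From now on, dots denote derivatives in $t$. Write $c_t=ar+br'$, with $a,b\ge0$ and $a\dot b-b\dot a>0$, and write
\[
\cL_t(r)=2\pi(\xi+ix),\qquad\cL_t(r')=2\pi(\xi'+iy).
\]
The equation $\cL_t(c_t)=2\pi i$ says that $ax+by=1$ and that $(\xi,\xi')=m(-b,a)$ for some function $m$. Then $\det\cL=-4\pi^2m$, so $m\ne0$. Since $v$ is constant, the Schl\"afli formula gives $a\dot x+b\dot y=0$. Thus $(\dot x,\dot y)=n(-b,a)$ for some function $n$. Differentiating $a\xi+b\xi'=0$, we find
\[
\frac{\det\dot\cL}{4\pi^2}=\dot\xi\dot y-\dot\xi'\dot x=n(a\dot\xi+b\dot\xi')=-n(\dot a\xi+\dot b\xi')=-nm(a\dot b-b\dot a).
\]
Therefore $n\ge0$, which means that $x$ is non-increasing and $y$ is non-decreasing.

At $t=0$ we have $\xi=0$ and $x=1$. At $t=1$ we have $\xi'=0$ and $y=1$. Hence
\[
\frac{\re J}{4\pi^2}=-y(0)-\int x\,dy+\int\xi\,d\xi'
=-1+\int(1-x)\,dy+\frac12\int m^2(a\dot b-b\dot a)\,dt .
\]
In the last expression, the first integral is non-negative and the second is positive.
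\end{proof}

For distinct slopes $r,r'$ at distance $\Delta$, there is an integer $u$ coprime to $\Delta$ with $(r+ur')/\Delta\in\Lambda$. The following proposition, proved in Section~\ref{sec:cobordism}, connects $J$ with Lemma~\ref{lem:dedekind}.

\begin{proposition}\label{prop:k}
Let $M$ be irreducible with incompressible boundary, let $P$ be the JSJ piece containing $\partial M$, and let $r,r'$ be a cosmetic pair. There is a number $k$ of the form $\pm3\Delta\pm12\Delta\,s(u,\Delta)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $P$ is hyperbolic, then $\re J(r,r';c_t)=2\pi^2k$ for every path $c_t$ in $\cD$ from $r$ to $r'$ or to $-r'$.
\item Suppose that $P$ is Seifert fibered, that $r-r'$ is a multiple of the fiber, and that $P(r)$ and $P(r')$ have non-empty incompressible boundary. Then $|k|=2$.
\end{enumerate}
\end{proposition}

\section{Proof of the main theorems}

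\subsection{Proof of Theorem~\ref{thm:hyp}}
Both parts come from a single statement.

\begin{theorem}\label{thm:key}
Let $M$ be irreducible, and suppose that the JSJ piece $P$ containing $\partial M$ is hyperbolic. A slope $r\in\cD$ with $v(r)<\delta(P)$ belongs to no cosmetic pair.
\end{theorem}

\begin{proof}
Suppose that $r,r'$ is a cosmetic pair, and let $Z$ be the union of the other pieces. Since $P(r)$ is hyperbolic,
\begin{equation}\label{eq:vols}
\Vol(P)-v(r)+\|Z\|=\|M(r)\|=\|M(r')\|\le\|P(r')\|+\|Z\|.
\end{equation}
The ray through $r'$ contains a point $tr'\in\cD$ whose deficit exceeds $v(r)$. By Lemma~\ref{lem:cone} and \eqref{eq:vols}, we must have $t<1$. So $r'\in\cD$ and $P(r')$ is hyperbolic. Equality then holds in \eqref{eq:vols}, which gives $v(r')=v(r)$.

Let $c_t$ and $c'_t$ be the arcs of this level curve from $r$ to $r'$ and from $r$ to $-r'$, as in Proposition~\ref{prop:convex}. That proposition and Proposition~\ref{prop:k}(a) give
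\begin{align*}
2\pi^2k&=\re J(r,r';c_t)>-4\pi^2,\\
2\pi^2k&=\re J(r,r';c'_t)=-\re J(r,-r';c'_t)<4\pi^2.
\end{align*}
Thus $|k|<2$, contradicting Lemma~\ref{lem:dedekind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
The length bound in (a) follows from Theorem~\ref{thm:key} and Lemma~\ref{lem:delta}. Any two slopes of normalized length at most $7.5832$ are at distance at most $57$. By \cite[Lemma 8.2]{Ago}, applied with the prime $59$, there are at most $60$ such slopes.

For (b), let $A_0$ be the constant of Proposition~\ref{prop:area} for $v_0=1000$. Suppose that the cusp area is at least $A_0$ and that $r,r'$ is a cosmetic pair. By (a), both slopes have length less than $8$. The product of the lengths of two distinct slopes is at least $1$. So every slope has length at least $1/8$, and we may assume that $|r|\ge1$. In particular $\delta(P)\ge1000$.

On the ray through $r$ we have $v<0.2$ where $|c|\ge8$, and $\dot v\le4v$ by \eqref{eq:ode}. So $v<0.2\cdot8^4<820$ for as long as $|c|\ge1$. It follows that $r\in\cD$ and $v(r)<\delta(P)$, contradicting Theorem~\ref{thm:key}.
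\end{proof}

\subsection{Proof of Theorem~\ref{thm:distance}}
It remains to treat Seifert pieces. For a Seifert manifold $S$, write $\chi(S)$ for the Euler characteristic of its base orbifold. Filling $S$ along a slope at distance $a\ge1$ from the fiber gives a Seifert manifold and raises $\chi$ by $1/a$. The result has compressible boundary only if it is a solid torus. Filling along the fiber gives a connected sum of solid tori, lens spaces and copies of $S^1\times S^2$. Call any such connected sum \emph{degenerate}, allowing a single summand.

For a compact three-manifold $Z$ with toral boundary, let $\kappa(Z)$ be the sum of $\max\{0,-\chi(S)\}$ over the Seifert JSJ pieces $S$ of its prime summands. Since $\chi$ is additive when fibrations match, $\kappa$ can be computed from any decomposition along incompressible tori into hyperbolic and Seifert pieces. Order the pairs $\cx(Z)=(\|Z\|,\kappa(Z))$ lexicographically.

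\begin{lemma}\label{lem:complexity}
Let $Z$ be irreducible with incompressible toral boundary, and possibly disconnected. Let $Z'$ be obtained by filling some of its boundary tori. Then $\cx(Z')\le\cx(Z)$. The inequality is strict if a filled torus lies on a JSJ piece that is hyperbolic or has $\chi<0$.
\end{lemma}

\begin{proof}
We induct on the number of pieces. If a hyperbolic piece is filled, then $\|Z'\|<\|Z\|$ by Lemma~\ref{lem:cone} and subadditivity. So assume that only Seifert pieces are filled. If none of them becomes degenerate, then the JSJ tori stay incompressible and each filled piece has larger $\chi$ than before. Both claims follow.

Otherwise some piece $S$ becomes degenerate. Then $Z'$ is obtained from a filling of $Z\setminus S$ by taking connected sums among its components and with degenerate manifolds. Apply the inductive hypothesis to $Z\setminus S$, noting that $\cx(Z\setminus S)\le\cx(Z)$, with strict inequality if $\chi(S)<0$.
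\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
By uniqueness of prime decompositions, we may assume that $M$ is irreducible. We induct on the number of JSJ pieces. Let $S$ be the piece containing $\partial M$. If $S$ is hyperbolic, then Theorem~\ref{thm:hyp}(a) gives $\Delta(r,r')\le7.5832^2<58$. If $M$ is Seifert fibered, then it has no cosmetic pair, by Rong \cite{YRong} and Matignon \cite{Mat}. So assume that $S$ is Seifert fibered with at least two boundary tori, in which case $\chi(S)<0$. Let $f$ be its fiber slope on $\partial M$, and let $Z$ be the union of the other pieces.

Call a slope $r$ \emph{regular} if $S(r)$ is not degenerate. In that case $M(r)$ is aspherical, and
\begin{equation}\label{eq:regular}
\cx(M(r))=\Big(\|Z\|,\ \kappa(Z)-\chi(S)-\frac1{\Delta(r,f)}\Big)\ge\cx(Z).
\end{equation}
The irregular slopes are $f$ and, if $S$ is a cable space, the slopes at distance one from $f$.

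\emph{Case 1: $r$ is regular and $r'$ is not.} The manifold $M(r')$ is a connected sum of fillings of the components of $Z$ and of closed degenerate manifolds. By Lemma~\ref{lem:complexity}, $\cx(M(r'))<\cx(Z)$ unless every component of $Z$ is a twisted $I$-bundle over the Klein bottle. In that exceptional case $M(r')$ is not aspherical. Either way the pair is not cosmetic.

\emph{Case 2: neither slope is regular.} If one of them is $f$, then $\Delta(r,r')=1$. Otherwise $S$ is a cable space with a singular fiber of order $p\ge2$. Then $S(r)$ and $S(r')$ are solid tori whose meridians are at distance $p^2\Delta(r,r')$ \cite{Gor83}. These meridians form a cosmetic pair for $Z$, and the inductive hypothesis applies.

\emph{Case 3: both slopes are regular.} By \eqref{eq:regular}, they have the same distance $a$ from $f$. So we can orient them so that $r-r'$ is a multiple of $f$.

Suppose first that $\chi(S(r))<0$. Then the JSJ decompositions of $M(r)$ and $M(r')$ are inherited from that of $M$. Each boundary torus of a Seifert piece with $\chi<0$ has a canonical real direction transverse to the fiber. If the adjacent piece is hyperbolic, take the direction orthogonal to the fiber in its cusp metric. If the adjacent piece is Seifert, take its fiber, using the fibration over the disk for a twisted $I$-bundle. These directions give each Seifert piece with $\chi<0$ a real Euler number, and the sum of these numbers is an invariant of the oriented manifold. The sums for $M(r)$ and $M(r')$ differ by $\pm\Delta(r,r')/a^2$, so the pair is not cosmetic.

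Finally, suppose that $\chi(S(r))=0$. The base of $S(r)$ is then an annulus, a M\"obius band, or a disk with two cone points of order two. So $a\le2$. It follows that $r-r'=\pm maf$ for an integer $m\ge1$, that $\Delta=ma^2$, and that we may take $u=ma-1$. For both values of $a$, the reciprocity law gives
\[
12\,s(u,\Delta)=3-m-2/\Delta .
\]
If $m\ge7$, then the number $k$ of Proposition~\ref{prop:k} satisfies $|k|\ge(m-6)\Delta+2>2$, contradicting part (b) of that proposition. So $m\le6$ and $\Delta\le24$.
\end{proof}

\section{The orbifold cobordism}\label{sec:cobordism}

In this section we prove Proposition~\ref{prop:k}.

\subsection{The cobordism and its signature}
Let $xr+yr'\in H$ act on $\C^2$ by $(e^{2\pi ix},e^{2\pi iy})$. The lattice $\Lambda$ acts through the cyclic group $G$ generated by $(e^{2\pi i/\Delta},e^{2\pi iu/\Delta})$, which acts freely away from the origin. So $T=H/\Lambda$ acts on $\C^2/G$, and the orbit space is the quadrant with coordinates $(|z_1|,|z_2|)$. Let $N\subset\C^2/G$ be the part lying over the pentagon
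\[
\Pi=\{|z_1|\le1,\ |z_2|\le1,\ |z_1|+|z_2|\le3/2\}.
\]
Two sides of $\Pi$ lie on the axes. The vector field $r$ vanishes over one of them, and $r'$ vanishes over the other. The other three sides form an arc $e$. Over them lie, in order, a solid torus $V$ with meridian $r$, a copy of $[0,1]\times T$, and a solid torus $V'$ with meridian $r'$. Let $e_0$ be the initial point of $e$, which corresponds to the core of $V$.

Glue $[0,1]\times M$ to $N$ along $[0,1]\times T$. The result is an oriented orbifold $W$ with one singular point and with $\partial W=-M(r)\sqcup M(r')$.

\begin{lemma}\label{lem:sign}
If $r,r'$ is a cosmetic pair, then $\sign(W)=\pm1$.
\end{lemma}

\begin{proof}
Use rational coefficients. The rational longitude is the only slope whose filling has first Betti number $b_1(M)$, so it is neither $r$ nor $r'$. Hence $H_2(M)$ surjects onto $H_2(M(r))$ and onto $H_2(M(r'))$. Since $N$ is contractible, $H_2(W)=H_2(M,\partial M)$. The radical of the intersection form of $W$ is the image of $H_2(\partial W)$, which is the image of $H_2(M)$. This has codimension one in $H_2(M,\partial M)$. So the intersection form has rank one.
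\end{proof}

\subsection{The Pontryagin integral}

\begin{lemma}\label{lem:N}
There is a sign $\epsilon$, depending only on orientations, such that every $T$-invariant connection on $N$ satisfies
\[
\epsilon\,4\pi^2\Delta\int_Np_1(\nabla)=\tr(\Phi_r\Phi_{r'})(e_0)+\int_e\beta,\qquad\beta=\tr(\Phi_r\nabla\Phi_{r'}).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:torus}(b) with the basis $r,r'$. The form $d\theta_1\wedge d\theta_2$ has integral $\pm1/\Delta$ over an orbit. By Stokes' theorem on the slice where $z_1$ and $z_2$ are real and non-negative, we get $4\pi^2\Delta\int_Np_1=\pm\int_{\partial\Pi}\beta$.

On the side where $r'$ vanishes, \eqref{eq:moment} gives $\nabla\Phi_{r'}=0$, so $\beta=0$. On the side where $r$ vanishes, $\nabla\Phi_r=0$, so $\beta=d\tr(\Phi_r\Phi_{r'})$. At the origin, $\Phi_r$ and $\Phi_{r'}$ generate rotations of complementary planes, so their product is zero. The integral over this side is therefore $\tr(\Phi_r\Phi_{r'})(e_0)$.
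\end{proof}

\subsection{Proof of Proposition~\ref{prop:k}}
Under the hypotheses of (a) or (b), the JSJ tori of $M$ remain incompressible in both fillings, and the fillings are aspherical. Let $\nabla$ be any connection on $W$ that restricts to adapted connections on the two boundary components. Cap off these components by smooth four-manifolds, and apply the signature theorem for orbifolds \cite{Kaw}. The cone point has signature defect $\pm4s(u,\Delta)$, so
\[
\re\int_Wp_1(\nabla)=3\eta(M(r'))-3\eta(M(r))+3\sign(W)\pm12\,s(u,\Delta).
\]
The eta invariants cancel by Proposition~\ref{prop:eta}. So $k=\epsilon\Delta\re\int_Wp_1(\nabla)$ does not depend on $\nabla$, and by Lemma~\ref{lem:sign} it has the required form. We compute it using a convenient connection.

(a) Realize the path $c_t$ by a smooth family of hyperbolic metrics on $P$, constant near $t=0$ and $t=1$, and invariant under fixed torus actions near the boundary components. The two end metrics extend $T$-invariantly over $V$ and $V'$. Give $\{t\}\times P$ the flat connection of the metric at time $t$. In the other cusps, cut off the moment maps and join the result to a fixed adapted connection on the other pieces of $M$. Use the product connection in the $t$ direction, use the flat connections on $V$ and $V'$, and extend $T$-invariantly over $N$.

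The Pontryagin form vanishes on $[0,1]\times M$. Indeed, where the slices are flat, the curvature is divisible by $dt$. In the other cusps, Lemma~\ref{lem:torus}(b),(c) applies with $\Psi$ nilpotent. On the other pieces, the connection is pulled back from $M$.

Now apply Lemma~\ref{lem:N} and \eqref{eq:tube}. We have $\tr(\Phi_r\Phi_{r'})(e_0)=2\cL_0(r)\cL_0(r')$. Over $V$ and $V'$ the moment maps are parallel, so $\beta=0$. Over $[0,1]\times T$, Lemma~\ref{lem:torus}(c) gives $\beta=2\cL_t(r)\,d\cL_t(r')$. Hence $4\pi^2k=2\re J(r,r';c_t)$.

(b) On $[0,1]\times M$, use the pullback of an adapted connection on $M$, with vanishing moment maps near $\partial M$. Its Pontryagin form is zero. The fiber acts locally freely on $V$ and $V'$, so we can extend $T$-invariantly over these solid tori with vanishing moment map for the fiber. Then extend $T$-invariantly over $N$.

Since $r-r'$ is a multiple of the fiber, $\Phi_r=\Phi_{r'}$ along $e$, and so $\beta=\frac12d\tr\Phi_r^2$ there. At each endpoint of $e$, this endomorphism generates a full rotation of the plane normal to the core. Thus $\tr\Phi_r^2=-8\pi^2$ at both endpoints. Lemma~\ref{lem:N} gives $4\pi^2k=-8\pi^2$. \qed

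\section{Cusp area constraints}\label{sec:area}

It remains to prove Proposition~\ref{prop:area}. Once the visual area is large, the packing estimate of Theorem~\ref{thm:HK}(d) says nothing. We instead control the tube radius by the $L^2$ norm of the deformation. Bromberg used this idea to drill long geodesics \cite{Bro}.

Fix a ray, and restrict to the part of it in $\cD$ where $v\le v_0$. Constants denoted by $C$, and all bounds below, depend only on $v_0$. By \eqref{eq:ode} we have $\cA\le8v_0$. Put
\[
a=8v_0\sinh(R_0+1)\cosh(R_0+1),
\]
and define $R=R(\tau)$ by $\cA\sinh R\cosh R=a$. Then $R\ge R_0+1$, and $T_R$ has area $a$. Let $D=2(\hat R-R)$. As $\tau\to-\infty$, the torus $T_R$ converges to the horospherical torus of area $a$, and $D$ converges to $\log(A_P/a)$, where $A_P$ is the cusp area.

We work on the initial segment of the ray where $D\ge10$. There $D$ is the length of a shortest essential arc $\gamma$ from $T_R$ to itself outside the tube. This arc runs radially out to the boundary of the maximal tube and then radially back. Let $p$ and $q$ be the points of $\gamma$ at distance $1$ from its ends. By \eqref{eq:bounds} and the definition of $R$,
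\begin{equation}\label{eq:small}
|\zeta|\le C\cA,\qquad\|\omega\|_{L^2}\le C\cA,\qquad\text{where }\cA=2\dot v .
\end{equation}

\begin{lemma}\label{lem:pointwise}
The torus $T_{R+1}$ has bounded diameter. On this torus, and on the part of $\gamma$ between $p$ and $q$, we have $|\omega|\le C\dot v$.
\end{lemma}

\begin{proof}
By \eqref{eq:zeta}, the conformal structure induced on $H$ by $\cL$ moves in the hyperbolic plane with speed at most $C|\zeta|$. By \eqref{eq:small}, it stays a bounded distance from its initial value, which is the cusp shape. The conformal structure of $T_R$ is a bounded distance from that of $\cL$, since $R\ge R_0$. All slopes have normalized length at least $1/8$, and $T_R$ has area $a$. So the systole of $T_R$ is bounded below, and the diameters of $T_R$ and $T_{R+1}$ are bounded above.

Radial projection onto $T_R$ does not increase lengths. So the injectivity radius is bounded below at all points with $R+1\le\rho\le\hat R-1$. The remaining points of $\gamma$ between $p$ and $q$ lie within distance $1$ of such a point, so the injectivity radius is bounded below there as well. Interior elliptic estimates now bound $|\omega|$ by $C\|\omega\|_{L^2}$, and we apply \eqref{eq:small}.
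\end{proof}

Choose generators $g_1,g_2$ of $\pi_1(T_{R+1},p)$ that are represented by loops of bounded length. Develop into $\mathbb H^3$, and measure the size of Killing fields at $p$.

\begin{lemma}\label{lem:surface}
If the holonomies of $g_1$ and $g_2$ move with speed at most $\varepsilon$, then the developed image of $T_R$ moves near $p$ with normal speed at most $C\varepsilon$.
\end{lemma}

\begin{proof}
The holonomies are $\exp X_1$ and $\exp X_2$, where $X_1,X_2$ are the Killing fields that generate the torus action. The surface is the level set $|X_1\wedge X_2|=a$. Along it, the gradient of $|X_1\wedge X_2|$ has norm $a(\coth R+\tanh R)\ge2a$. So it suffices to bound the speed of $(X_1,X_2)$.

This pair lies in the manifold of pairs of Killing fields that are proportional over $\C$ and independent over $\R$. In any such pair, at least one member is loxodromic or parabolic. The exponential map is a local diffeomorphism at that member, and the other member is a complex multiple of it. Hence $(X_1,X_2)\mapsto(\exp X_1,\exp X_2)$ is an immersion on this manifold. As seen from $p$, our pairs are bounded and satisfy $|X_1\wedge X_2|(p)\ge a$. They therefore range over a relatively compact subset of the manifold, and the bound follows.
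\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:area}]
We claim that $|\dot D|\le CD\dot v$ almost everywhere on the segment where $D\ge10$. Locally, $D$ is the minimum of the lengths of finitely many common perpendiculars between lifts of $T_R$. So it suffices to estimate the derivative of the length of $\gamma$.

Lift $\gamma$ to the universal cover. There $\omega=d\psi$ for a function $\psi$ with values in the Killing fields of $\mathbb H^3$, which we normalize by $\psi(p)=0$. After conjugating the family of holonomy representations, its derivative is the cocycle
\[
z(g)=\psi(gx)-\operatorname{Ad}_g\psi(x),
\]
which does not depend on the point $x$.

Taking $x=p$ and using Lemma~\ref{lem:pointwise}, we see that $z(g_1)$ and $z(g_2)$ have size at most $C\dot v$ at $p$. By Lemma~\ref{lem:surface}, the surface at the initial end of $\gamma$ moves with speed at most $C\dot v$. Now take $x=q$. On the corresponding generators at the other end, $z$ differs from the coboundary of $\psi(q)$ by terms of size at most $C\dot v$ at $q$. So the surface at that end moves by the Killing field $\psi(q)$, up to an error of at most $C\dot v$.

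The component of a Killing field along a geodesic is constant. Since $\psi(q)=\int_p^q\omega$, the component of $\psi(q)$ along $\gamma$ is at most $\int_p^q|\omega|\le CD\dot v$. The first variation formula now proves the claim.

Integrating the claim gives $D\ge e^{-Cv_0}\log(A_P/a)$. If $A_P$ is large enough in terms of $v_0$, then this exceeds $10$. So $D>10$ and $\hat R>R_0+6$ for as long as $v\le v_0$. By Theorem~\ref{thm:HK}(a) and \eqref{eq:ode}, the ray can be followed until $v=v_0$. The ray was arbitrary, so $\delta(P)\ge v_0$.
\end{proof}

\end{document}
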